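\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.4in]{geometry}

\newcommand{\BA}{\mathbb A}\newcommand{\BF}{\mathbb F}\newcommand{\BG}{\mathbb G}
\newcommand{\BP}{\mathbb P}\newcommand{\BQ}{\mathbb Q}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CC}{\mathcal C}\newcommand{\CH}{\mathcal H}\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}\newcommand{\CV}{\mathcal V}\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\tube}[1]{\mathopen{]}#1\mathclose{[}}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}
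\numberwithin{theorem}{subsection}

\begin{document}

\title{On split coverings of $p$-adic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the splitting of finite \'etale coverings can be tested on a finite set of points, chosen once and for all, with no restriction on the degree or on the Galois group.

More precisely, every scheme of finite type over a $p$-adic field has finitely many closed points such that a covering which splits at these points splits at all closed points. Over a number field, the \'etale fundamental group of a connected normal variety is the closed normal subgroup generated by finitely many decomposition groups. This is a non-abelian counterpart of the Katz--Lang finiteness theorem. The main point is a bound, independent of the degree, for the volume of the split locus of a covering which ramifies along the special fiber of an integral model. As applications, we characterize the coverings arising from Drinfeld's uniformization by finitely many of their fibers, and for large $p$ we lift to characteristic zero Ihara's theorem on the supersingular points of modular curves.
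\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Shimura variety, local or global, is a tower of finite \'etale coverings, and an integral model singles out the coverings which extend over it. In the absence of a moduli problem, what one knows about a covering is usually pointwise: at each classical point it gives a finite Galois set. Both kinds of information appear in the work of Pappas and Rapoport on integral local Shimura varieties. In \cite[\S 4.7]{PR} they deduce from their integral theory that the covering attached to a quasi-parahoric group and its neutral component is split. They compare this with a theorem of Wintenberger, which gives the splitting above each classical point. The present paper is about the passage in the opposite direction, from points to the integral model, for an arbitrary variety. How many points does one need?

Several pointwise criteria are known. Cadoret and Tamagawa \cite{CT} show that a local system extends to a smooth model if it is unramified at sufficiently many points, and Guo and Yang \cite{GY} prove a criterion of this kind for crystalline local systems. For applications to integral models of Shimura varieties, see Gatine \cite{Ga}. In these results the test set is infinite. We ask for a \emph{finite} set which works for \emph{all} coverings at the same time, the condition being that the covering splits completely.

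For special classes of coverings such a set is known to exist. Let $X$ be a smooth geometrically connected variety over a number field. Coverings of bounded degree can be handled by Hilbert's irreducibility theorem. So can abelian coverings, thanks to the finiteness theorem of Katz and Lang \cite{KL}; for curves over a $p$-adic field the abelian theory is due to Saito \cite{Sa}. If $X$ has good reduction at a place above $p$, Galois coverings of degree prime to $p$ can be handled by Grothendieck's specialization theorem and the Weil bound. Ihara \cite{Ih2} and Bost \cite{Bo} proved Lefschetz theorems for certain horizontal divisors on arithmetic surfaces, but these require control of the covering along the vertical fibers. In the other direction, Frey, Kani and V\"olklein \cite{FKV} found projective curves over number fields with infinitely many connected coverings split at one and the same rational point.

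The difficulty in general is that a covering may be wildly ramified at every prime that one has chosen in advance. Its split locus is then an open and closed set of $p$-adic points, but the known bounds for the size of the balls which make up this set deteriorate with the degree.

We prove that a finite test set always exists. Over a $p$-adic field it detects the coverings which split at all closed points (Theorem \ref{thmLocal}). Over a number field it detects all non-trivial coverings (Theorem \ref{thmGlobal}). For instance, for each number field $F$ there is an integer $m$ such that no Belyi map over $F$ of degree $>1$ has only $F$-rational points in its fibers above $2,3,\dots,m$.

The proof makes no use of ramification groups. Its starting point is a result of Stoll \cite{St}, obtained for the purposes of Chabauty's method. It says that the rational points of a curve of genus $g$ over a $p$-adic field with residue field $\BF_q$ are covered by $O(qg)$ discs and $O(g)$ annuli. We apply this to a Galois covering of degree $N$, whose genus is $O(N)$. Each split point has $N$ rational preimages, so $N$ cancels from the resulting estimates. To pass to higher dimension we restrict the covering to random lines. This idea is borrowed from low-degree testing \cite{RS}, and here it propagates the splitting from a field to its unramified quadratic extension.

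What is not proved here? We do not know whether a finite set can test the weaker condition of being unramified, because the number of discs in Stoll's result grows with $q$. Also, we use the Riemann--Hurwitz formula. Our results therefore reach local Shimura varieties only through the algebraic varieties which they uniformize, and we add nothing to the representability theorems of \cite{PR}.

\section{Statements of the main results}

\subsection{Split coverings}\label{ss:split}
We denote by $K$ a finite extension of $\BQ_p$, with ring of integers $O$, uniformizer $\pi$ and residue field $k=\BF_q$. We normalize $v(\pi)=1$ and $|\pi|=q^{-1}$, and set $e=v(p)$. We write $K_n$, $O_n$, $k_n$ for the unramified extension of degree $n$. Schemes over $O$ are of finite type and are denoted by script letters, their generic fibers by roman letters.

A \emph{covering} is a finite \'etale morphism $Y\to X$. It is \emph{trivial} if $Y$ is a disjoint sum of copies of $X$. It \emph{splits} at a closed point, or at a point with values in a field, if its pull-back to this point is trivial.

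A \emph{torsor} always means a torsor under a finite constant group. A covering of degree $n$ corresponds to a torsor under the symmetric group $S_n$, compatibly with base change, and one is trivial if and only if the other is. So it suffices to prove the theorems below for torsors. A torsor $Y$ splits at $x\in X(K)$ if and only if $x$ lies in the image of $Y(K)$. The set of these points is open and closed.

If $\CV$ is smooth over $O$ of relative dimension $d$, we denote by $\vol$ the measure on $\CV(O)$ which gives mass $q^{-Md}$ to each fiber of $\CV(O)\to\CV(O/\pi^M)$. These fibers are the \emph{classes modulo $\pi^M$}, and for $M=1$ the \emph{residue classes}.

\subsection{The finiteness theorems}

\begin{theorem}\label{thmLocal}
Let $X$ be a scheme of finite type over $K$. There is a finite set $\Sigma$ of closed points of $X$ such that every covering of $X$ which splits at $\Sigma$ splits at all closed points of $X$.
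\end{theorem}

Such a covering need not be trivial, as the Tate curve shows. Over a global field this phenomenon disappears.

\begin{theorem}\label{thmGlobal}
Let $F$ be a finitely generated field of characteristic zero, and let $X$ be a connected normal scheme of finite type over $F$. There is a finite set $\Sigma$ of closed points of $X$ such that every covering of $X$ which splits at $\Sigma$ is trivial. Equivalently, $\pi_1(X)$ is topologically generated by the conjugates of the decomposition groups of the points of $\Sigma$.
\end{theorem}

Both theorems follow from a statement about integral models.

\begin{definition}
A \emph{semi-stable pair} $(\CX,\CH)$ consists of an integral regular scheme $\CX$, proper and flat over $O$, and a possibly empty divisor $\CH$, flat over $O$, with the following properties. The divisor $\CX_k+\CH$ is reduced and has strict normal crossings, and the irreducible components of $\CX_k$ are geometrically irreducible.
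\end{definition}

\begin{theorem}\label{thmModel}
Let $(\CX,\CH)$ be a semi-stable pair and $U=X\smallsetminus H$. There is a finite set $\Sigma$ of closed points of $U$ such that, for every covering $Y$ of $U$, the following are equivalent:
\begin{itemize}
\item[1)] $Y$ splits at $\Sigma$.
\item[2)] $Y$ extends to a covering of $\CX$ which is trivial over each irreducible component of $\CX_k$.
\end{itemize}
\end{theorem}

For curves with good reduction there is a quantitative form.

\begin{theorem}\label{thmCurve}
There is an absolute constant $c_1$ with the following property. Let $\CX$ be a smooth proper curve over $O$ with geometrically connected fibers of genus $g\geq 2$.
\begin{itemize}
\item[a)] If a covering of $X$ does not extend to a covering of $\CX$, then the set of points of $\CX(O)$ at which it splits has volume at most $c_1(g-1)/q$.
\item[b)] Let $B\subset\CX(k)$ have more than $c_1(g-1)$ elements. There is a finite set $\Sigma\subset\CX(O)$ with reduction $B$ such that every covering of $X$ which splits at $\Sigma$ extends to a covering of $\CX$.
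\end{itemize}
\end{theorem}

\subsection{Two applications to Shimura varieties}
These concern the two classical integral local Shimura varieties, those of Drinfeld and of Lubin--Tate.

Let $\Omega$ be Drinfeld's half space for $\mathrm{PGL}_{d+1}(K)$, and let $\widehat\Omega$ be its standard formal model over $O$, cf.\ \cite{Dr}. Let $\Gamma\subset\mathrm{PGL}_{d+1}(K)$ be discrete, cocompact and torsion-free. Then $\Gamma\backslash\widehat\Omega$ is the completion of a projective $O$-scheme $\CX_\Gamma$, cf.\ \cite{Mu}. We assume $\Gamma$ so small that $(\CX_\Gamma,\emptyset)$ is a semi-stable pair.

\begin{corollary}\label{corDr}
There is a finite set $\Sigma$ of closed points of $X_\Gamma$ such that the connected coverings of $X_\Gamma$ which split at $\Sigma$ are exactly the $X_{\Gamma'}$, for $\Gamma'\subset\Gamma$ of finite index.
\end{corollary}

Now let $N\geq 7$ be prime to $p$. Consider the complete modular curve of full level $N$ over the maximal unramified extension of $\BZ_p$, and twist its descent datum to $W(\BF_{p^2})$ by the central element $-p$ of $\mathrm{GL}_2(\BZ/N)$. Each connected component then descends to a smooth proper curve $\CX(N)$ over $W(\BF_{p^2})$, all of whose supersingular points are rational over $\BF_{p^2}$. The residue discs of these points are Lubin--Tate spaces. Ihara's theorem \cite{Ih1} states that a covering of the special fiber which splits at all supersingular points is trivial.

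\begin{corollary}\label{corIh}
Let $p>c_1+1$. There is a finite set of rational points in the supersingular residue discs of $\CX(N)$ such that every covering of the generic fiber $X(N)$ which splits at these points is trivial.
\end{corollary}

\subsection{The plan of the proof}
There are three steps.
\begin{itemize}
\item {\sl Step 1.} We prove two estimates for the split locus of a torsor over a curve, both independent of the degree. The first bounds its volume. The second bounds the number of classes modulo $\pi^M$ which it meets without containing them.
\item {\sl Step 2.} Over a smooth model of any dimension, the second estimate shows that a torsor which splits on a fine grid splits on a set of almost full measure. The first estimate, applied to lines, then shows that it splits at the generic point of the special fiber.
\item {\sl Step 3.} We conclude by purity, by alterations, and by a descent argument which costs finitely many more points.
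\end{itemize}

\subsection{The lay-out of the paper}
In \S\ref{s:prelim} we give criteria for a torsor to extend, and adapt Stoll's result to open curves. Steps 1, 2 and 3 are carried out in \S\ref{s:curves}, \S\ref{s:smooth} and \S\ref{s:proofs} respectively.

\section{Preliminaries}\label{s:prelim}

\subsection{Torsors along a smooth model}
Let $\CV$ be a smooth affine $O$-scheme of relative dimension $d$. Assume that $\CV_k$ is irreducible, with generic point $\eta$. Let $Y$ be a torsor over $V$, and let $\CY$ be the normalization of $\CV$ in $Y$. It is finite over $\CV$.

\begin{definition}
We say that $Y$ is \emph{unramified along $\CV$} if $\CY\to\CV$ is \'etale. We say that $Y$ is \emph{split along $\CV$} if in addition $\CY_k\to\CV_k$ is trivial.
\end{definition}

By Hensel's lemma, a torsor which is split along $\CV$ splits at all points of $\CV(O_n)$, for all $n$. For $x\in\CV(k)$ we denote by $\tube{x}\subset V^{\rm an}$ the tube of $x$, an open unit polydisc.

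\begin{lemma}\label{lemUnr}
Each of the following conditions implies that $Y$ is unramified along $\CV$.
\begin{itemize}
\item[a)] $\CY\to\CV$ is \'etale at one point above $\eta$.
\item[b)] $Y^{\rm an}$ has a section over $\tube{x}$, for some $x\in\CV(k)$.
\item[c)] The volume of the split locus of $Y$ in $\CV(O_n)$ does not tend to $0$ as $n\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
a) The group of the torsor acts transitively on the points above $\eta$. So $\CY\to\CV$ is \'etale in codimension one, and we apply the Zariski--Nagata purity theorem \cite[X, 3.1]{SGA1}.

b) The section gives a homomorphism of $\CO(\CV)$-algebras $\CO(\CY)\to\CO(\tube{x})$. By integrality its image consists of functions bounded by $1$, that is, of elements of $\widehat\CO_{\CV,x}$. Hence $Y$ is trivial over $\widehat\CO_{\CV,x}[1/p]$. Since $\CV$ is excellent, normalization commutes with the base change to $\widehat\CO_{\CV,x}$. So $\CY\to\CV$ is \'etale above $x$, and a) applies.

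c) By N\'eron's smoothening theorem \cite[\S 3.1, Thm.~3]{BLR}, there are a smooth $O$-scheme $\CY'$ and a morphism $\CY'\to\CY$ which is an isomorphism on generic fibers and is bijective on $O_n$-points for all $n$. Suppose that the Jacobian determinant of $\CY'\to\CV$ vanishes on all of $\CY'_k$. Then by the change of variables formula the split locus in $\CV(O_n)$ has volume at most
\[
q^{-n}\vol\CY'(O_n)=q^{-n(d+1)}\,\#\CY'(k_n),
\]
which tends to $0$. This is excluded, so $\CY'\to\CV$ is \'etale at some generic point $\xi$ of $\CY'_k$. The discrete valuation ring $\CO_{\CY',\xi}$ dominates $\CO_{\CV,\eta}$, and its fraction field is the function field of a component of $Y$. It is therefore a local ring of $\CY$, and a) applies.
\end{proof}

\subsection{Discs and annuli}
For a connected smooth curve $C$ over an algebraically closed field, of genus $g$ and with $s$ points at infinity, set $b(C)=2g+s+1$. For an arbitrary smooth curve over $K$, let $b(C)$ be the sum of these numbers over the geometric components. If $Y\to C$ is a covering of degree $N$, the Riemann--Hurwitz formula gives
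\begin{equation}\label{eqRH}
b(Y)\leq N\,b(C).
\end{equation}
By constructibility, $b$ is bounded on the fibers of any smooth separated family of curves over a $K$-scheme of finite type.

A \emph{disc} in $Y$ is an open subspace of $Y^{\rm an}$ which is $K$-isomorphic to $\{|z|<1\}$. An \emph{annulus} is one which is $K$-isomorphic to $\{\alpha<|z|<1\}$, where $0\leq\alpha<1$. The \emph{levels} of an annulus are the integers $v(z)$ attained at its $K$-points. The $K$-points of a given level are covered by $q-1$ disjoint discs $\{|z-a|<|a|\}$.

We use the following result of Stoll \cite[Prop.~5.3]{St}. Let $\overline Y$ be a smooth projective geometrically connected curve over $K$ of genus $g\geq2$. Then, for some $0\leq\tau\leq g$, the set $\overline Y(K)$ is the disjoint union of the sets of $K$-points of at most $(5q+2)(g-1)-3q(\tau-1)$ discs and at most $2g-3+\tau$ annuli. Only the order of magnitude of these bounds will matter.

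\begin{lemma}\label{lemStoll}
There is an absolute constant $c_0$ such that, for every smooth curve $Y$ over $K$, the set $Y(K)$ is the disjoint union of the sets of $K$-points of at most $c_0\,q\,b(Y)$ discs and at most $c_0\,b(Y)$ annuli in $Y$.
\end{lemma}

\begin{proof}
We may assume that $Y$ is connected and has a $K$-point. Write $Y=\overline Y\smallsetminus T$, where $\overline Y$ is projective of genus $g$ and $T$ has $s$ geometric points.

Suppose first that $T=\emptyset$. For $g\geq2$ we have Stoll's result, and for $g=0$ there are $q+1$ discs. A Tate curve needs $q-1$ discs and one annulus. For any other elliptic curve we take the tubes of the $k$-points of the N\'eron model, of which there are at most $4q$.

It remains to subdivide the discs and annuli of $\overline Y$ which meet $T$. Consider a disc $\{|z|<1\}$ which contains $n\geq1$ geometric points of $T$, and its subdiscs $D(a,i)=\{|z-a|<|\pi|^i\}$, with $a\in\pi O$ and $i\geq0$. If the $n$ points lie in such subdiscs of arbitrarily small radius, then $n=1$, the point is rational, and its complement is an annulus. Otherwise let $D(a,i)$ be the smallest subdisc which contains all $n$ points. If $i\geq1$, the $K$-points outside $D(a,i)$ are covered by the annulus $|\pi|^i<|z-a|<1$ and by $q-1$ discs $D(a',i)$, none of which meets $T$. The $K$-points of $D(a,i)$ are covered by $q$ disjoint discs $D(a',i+1)$, each containing fewer than $n$ points of $T$. We repeat the procedure with those which meet $T$. By induction on $n$ it stops after at most $2n-1$ steps, and each step creates at most one annulus and $2q$ discs.

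Now consider an annulus which contains $n\geq1$ geometric points of $T$. At most $2n$ levels lie at distance $<1$ from the value of $v(z)$ at one of these points. We cover each such level by $q-1$ discs, which we treat as before. The other levels form at most $2n+1$ intervals of integers, and each interval is the set of levels of a subannulus which does not meet $T$.

In all we have added $O(qs)$ discs and $O(s)$ annuli.
\end{proof}

\section{The case of curves}\label{s:curves}

\subsection{The aim of this section}
Let $\CC$ be an affine $O$-scheme with an \'etale morphism $t\colon\CC\to\BG_{m,O}$. Let $b\geq b(C)$, and let $\delta$ be a bound for the cardinality of the geometric fibers of $t$. Let $\phi\colon Y\to C$ be a torsor of degree $N$, and let $S\subset\CC(O)$ be the set of points at which it splits. We prove two estimates in which $N$ does not appear.

\begin{proposition}\label{propVol}
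Assume that $\CC_k$ is geometrically irreducible.
\begin{itemize}
\item[a)] If $Y$ is not unramified along $\CC$, then $\vol(S)\leq 2c_0b/q$.
\item[b)] If $Y$ is unramified but not split along $\CC$, then $\vol(S)\leq\frac12+(b+1)/\sqrt q$.
\end{itemize}
\end{proposition}

Call a class modulo $\pi^M$ in $\CC(O)$ \emph{mixed} if it meets $S$ but is not contained in $S$.

\begin{proposition}\label{propMixed}
For all $M\geq1$, the number of mixed classes modulo $\pi^M$ is at most $cM$, where $c$ depends only on $K$, $b$ and $\delta$.
\end{proposition}

\subsection{Cells}\label{ss:cells}
Set $f=t\circ\phi$. Neither $f$ nor $df$ has a zero on $Y$. We give $Y(K)$ the measure $|df|$. Every point of $S$ has exactly $N$ preimages in $Y(K)$. Hence, for each open and closed $\beta\subset\CC(O)$,
\begin{equation}\label{eqPush}
\text{the preimage of $\beta$ in $Y(K)$ has measure } N\vol(\beta\cap S).
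\end{equation}

By Lemma \ref{lemStoll} and \eqref{eqRH}, we can fix a partition of $Y(K)$ into at most $c_0qbN$ discs and at most $c_0bN$ annuli. We call these the \emph{parts}. A \emph{cell} is either one of these discs, or one of the discs $\{|z-a|<|a|\}$ around a $K$-point $a$ of one of these annuli. The sets of $K$-points of the cells again form a partition of $Y(K)$.

Let $P$ be a cell, with a coordinate $w$ identifying it with the open unit disc. The functions $f$ and $df/dw$ have no zeros on $P$, so their absolute values are constant. We call $\sigma(P)=|df/dw|\in q^{\BZ}$ the \emph{size} of $P$. The set $P(K)$ has measure $\sigma(P)/q$.

\begin{lemma}\label{lemSize}
An annulus contains at most $q-1$ cells of any given size.
\end{lemma}

\begin{proof}
The Laurent series $z\,df/dz$ has no zeros on the annulus. So it has a dominant term $\gamma z^m$, and $|z\,df/dz|=|\gamma z^m|$ everywhere. Its constant term vanishes, so $m\neq0$. With $w=z/a-1$ we see that the cells of level $i$ have size $|\gamma|q^{-im}$.
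\end{proof}

Call a cell \emph{integral} if one of its $K$-points lies above $\CC(O)$.

\begin{lemma}\label{lemInt}
Let $P$ be an integral cell. Then $\phi(P)\subset\tube{x}$ for some $x\in\CC(k)$, and $\sigma(P)\leq1$. If $\sigma(P)=1$, then $\phi\colon P\to\tube{x}$ is an isomorphism.
\end{lemma}

\begin{proof}
Let a $K$-point of $P$ map into $\tube{x}$. Then $|f|=1$ on $P$, so $f=a_0+a_1w+\cdots$ lies in $O[\![w]\!]$. Hence $\sigma(P)=|a_1|\leq1$, and $f$ maps $P$ into $\tube{t(x)}$, isomorphically if $|a_1|=1$. Since $t$ is \'etale and separated, $\tube{x}$ is open and closed in $t^{-1}(\tube{t(x)})$ and maps isomorphically to $\tube{t(x)}$. As $P$ is connected, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{propVol}}
a) By Lemma \ref{lemUnr} b) and Lemma \ref{lemInt}, all integral cells have size at most $q^{-1}$. By \eqref{eqPush} and Lemma \ref{lemSize},
\[
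N\vol(S)=\sum_{P\text{ integral}}\frac{\sigma(P)}q\ \leq\ \frac{c_0qbN}{q^2}+c_0bN\,(q-1)\sum_{i\geq1}q^{-i-1}=\frac{2c_0bN}q .
\]

b) We may assume that $S\neq\emptyset$. Replace $\CC$ by the connected component which contains $\CC_k$, and $Y$ by one of the connected components above it. This does not change $S$, and $Y$ is now geometrically connected, of genus $g_Y\leq Nb/2$.

The special fiber $\CY_k$ consists of $N/n$ copies of a connected torsor $Z\to\CC_k$ of degree $n\geq2$. The curve $Z$ has a $k$-point, so it is geometrically connected, of genus $g_Z$ say. Now $\CY$ is open in a regular proper model of the smooth compactification of $Y$. The sum of the geometric genera of the components of the special fiber of such a model is at most $g_Y$, cf.\ \cite[\S\S 9.2, 9.5]{BLR}. Hence $(N/n)g_Z\leq g_Y$, which gives $2g_Z\leq nb$. By the Weil bound,
\[
q\vol(S)=\frac{\#Z(k)}n\leq\frac{q+1+2g_Z\sqrt q}n\leq\frac{q+1}2+b\sqrt q .
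\]
This implies the assertion. \qed

\subsection{Proof of Proposition \ref{propMixed}}
We need a standard $p$-adic form of Rolle's theorem. For a cell $P$, the set $P(K)\simeq\pi O$ is the union of $q^e$ cosets of $\pi^{e+1}O$. We call them the \emph{pieces} of $P$. Each has measure $q^{-e-1}\sigma(P)$.

\begin{lemma}\label{lemRolle}
The function $f$ maps each piece bijectively onto a ball of $K$ of the same measure.
\end{lemma}

\begin{proof}
Take the origin of $w$ in the piece, and write $f=a_0+a_1(w+\sum_{j\geq2}u_jw^j)$. Since $df/dw$ has no zeros, we have $ju_j\in O$. With $w=\pi^{e+1}y$ we obtain
\[
\frac{f-a_0}{a_1\pi^{e+1}}=y+\sum_{j\geq2}u_j\pi^{(e+1)(j-1)}y^j .
\]
As $v(j)\leq e(j-1)$, the coefficient of $y^j$ has valuation at least $j-1$. So the right side defines an isometry of $O$ onto itself.
\end{proof}

We count in two ways the pairs consisting of a mixed class $\beta$ and a part which has a $K$-point above $\beta$. By Lemmas \ref{lemInt} and \ref{lemRolle}, a piece of an integral cell maps bijectively onto a class in $\CC(O)$ modulo some power of $\pi$. This class lies in $S$, so it cannot contain a mixed class. Therefore \emph{a piece whose image meets a mixed class $\beta$ maps into $\beta\cap S$.}

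Fix a mixed class $\beta$, and set $u=\vol(\beta\cap S)>0$. The preimage of $\beta$ in $Y(K)$ is a union of pieces, each of measure at most $u$, and by \eqref{eqPush} it has measure $Nu$. A disc has $q^e$ pieces. The measures of the pieces of an annulus are powers of $q$, and by Lemma \ref{lemSize} each value occurs at most $(q-1)q^e$ times. Summing the geometric series, we see that each part contributes at most $q^{e+1}u$. Hence at least $Nq^{-e-1}$ parts have a $K$-point above $\beta$.

Now fix a part. If it is a disc, its $K$-points meet at most $q^e$ mixed classes. If it is an annulus, write $f=\sum_j a_jz^j$ and set
\[
h(i)=\min_{j\neq0}\,(v(a_j)+ij).
\]
As a function of a real variable, $h$ is concave and piecewise linear with non-zero slopes. So it takes each value at most twice. Suppose that the level $i$ contains an integral cell. Since $f$ has no zeros, $|f|=1$ on the whole circle $v(z)=i$. Thus $a_0\in O$ and $h(i)\in\BZ_{\geq0}$. There are at most $2M$ levels with $0\leq h(i)<M$, and they contain at most $2Mq^{e+1}$ pieces. On the levels with $h(i)\geq M$ we have $f\equiv a_0$ modulo $\pi^M$, so these levels together meet at most $\delta$ classes. Hence the $K$-points of the annulus meet at most $2Mq^{e+1}+\delta$ mixed classes.

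If $r$ denotes the number of mixed classes, the two counts give
\[
r\cdot Nq^{-e-1}\ \leq\ c_0qbN\cdot q^e+c_0bN\cdot(2Mq^{e+1}+\delta).
\]
We divide by $N$ and obtain the proposition. \qed

\section{The case of a smooth model}\label{s:smooth}

\subsection{The aim of this section}
Let $\CV$ be an affine $O$-scheme with an \'etale morphism
\[
t=(t_1,\dots,t_d)\colon\CV\to\BG_{m,O}^d,\qquad d\geq1,
\]
and assume that $\CV_k$ is geometrically irreducible. Let $\delta$ bound the cardinality of the geometric fibers of $t$.

\begin{theorem}\label{thmSmooth}
There is a finite set $\Sigma$ of closed points of $V$ such that every torsor over $V$ which splits at $\Sigma$ is split along $\CV$. One can choose $\Sigma$ so that the values of the $t_i$ on $\Sigma$ are algebraic over $\BQ$.
\end{theorem}

\subsection{Grids}
Let $R\subset O$ be a set of representatives of $O/\pi^M$. We call the finite set $\{x\in\CV(O)\mid t(x)\in R^d\}$ a \emph{grid of depth $M$}.

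\begin{proposition}\label{propGrid}
For every $\varepsilon>0$ there is an $M$ with the following property. Let $\Delta\subset\CV(O)$ be a union of residue classes, and let $Y$ be a torsor over $V$ which splits at all points of $\Delta$ in some grid of depth $M$. Then the set of points of $\Delta$ at which $Y$ does not split has volume at most $\varepsilon$.
\end{proposition}

\begin{proof}
There are finitely many residue classes, so it suffices to treat one. We identify it by $t$ with a product $\prod_i(a_i+\pi O)$. For $x$ in this class, let $x^{(i)}$ be obtained by replacing the first $i$ coordinates of $x$ by their representatives in $R$. Then $x^{(0)}=x$, and $Y$ splits at $x^{(d)}$. So if $Y$ does not split at $x$, there is an $i$ such that $Y$ splits at $x^{(i)}$ but not at $x^{(i-1)}$.

Fix $i$ and all coordinates of $x$ except the $i$-th. Then $x^{(i-1)}$ and $x^{(i)}$ lie on a fixed curve $\CC$, namely the fiber of $(t_j)_{j\neq i}\colon\CV\to\BG_m^{d-1}$ over an $O$-point. They lie in the same class modulo $\pi^M$ of $\CC(O)$, which is therefore mixed. The map $t_i\colon\CC\to\BG_m$ is \'etale, and $b(C)$ is bounded independently of the fiber. By Proposition \ref{propMixed}, $t_i(x)$ is confined to a set of measure at most $cMq^{-M}$, with $c$ depending only on $(\CV,t)$. By Fubini's theorem the non-split locus in our residue class has volume at most $dcMq^{-M}$, which tends to $0$ as $M\to\infty$.
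\end{proof}

\subsection{Lines}

\begin{proposition}\label{propLines}
There is an $n_0$ with the following property. Let $n\geq n_0$, and let $Y$ be a torsor over $V\otimes K_n$ whose non-split locus in $\CV(O_n)$ has volume at most $1/8$. Then $Y$ is split along $\CV\otimes O_n$.
\end{proposition}

\begin{proof}
We write $c',c''$ for constants which depend only on $(\CV,t)$. All conditions imposed on $n_0$ will also depend only on $(\CV,t)$.

\smallskip
{\sl The family of lines.} Let $\CL=\BA^d_O\times\BA^d_O$, and let
\[
\CC=\{(a,u,\lambda,x)\in\CL\times\BG_m\times\CV\mid t(x)=a+\lambda u\}.
\]
This scheme is affine, and \'etale over $\CL\times\BG_m$. So for $\ell\in\CL(O_n)$ the fiber $\CC_\ell$, with the coordinate $\lambda$, is a curve over $O_n$ as in \S\ref{s:curves}. We have $b(C_\ell)\leq b$, with $b$ independent of $\ell$ and $n$.

The scheme $\CC_k\times_{\CL_k}\CC_k$ is \'etale over $\CL_k\times\BG_m^2$, so the open subset $\lambda\neq\lambda'$ is dense in it. On this subset $(a,u)$ is determined by $(\lambda,\lambda',x,x')$, which identifies the subset with an open subscheme of $\BG_m^2\times\CV_k\times\CV_k$. Hence $\CC_k\times_{\CL_k}\CC_k$ is irreducible. It follows that the generic fiber of $\CC_k\to\CL_k$ is geometrically irreducible, and so are the fibers outside a hypersurface of $\CL_k$. Using the Lang--Weil estimate \cite{LW}, we conclude that for all $\ell\in\CL(O_n)$ outside a set of volume at most $c'q^{-n}$,
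\begin{equation}\label{eqGood}
\CC_\ell\otimes k_n\text{ is geometrically irreducible, and }\vol\CC_\ell(O_n)\geq1-c'q^{-n/2}.
\end{equation}

\smallskip
{\sl Doubling the degree.} For a multiple $m$ of $n$, let $\varepsilon_m$ be the volume of the non-split locus of $Y$ in $\CV(O_m)$. We claim that, if $n_0$ is large enough,
\begin{equation}\label{eqDouble}
\varepsilon_n\leq1/8\quad\Longrightarrow\quad\varepsilon_{2n}\leq c''q^{-n}.
\end{equation}
For $w\in O_n^d$, let $\psi(w)$ be the number of non-split points $x\in\CV(O_n)$ with $t(x)=w$. Then $0\leq\psi\leq\delta$ and $\int\psi=\varepsilon_n$. For $\ell=(a,u)$, the non-split locus in $\CC_\ell(O_n)$ of the pull-back of $Y$ has volume
\[
\Psi(\ell)=\int_{O_n^\times}\psi(a+\lambda u)\,d\lambda .
\]
We regard $\Psi$ as a random variable on $\CL(O_n)$. Its mean is at most $1/8$. If $\lambda-\lambda'$ is a unit, the variables $a+\lambda u$ and $a+\lambda'u$ are independent. The remaining pairs $(\lambda,\lambda')$ have measure at most $q^{-n}$, so the variance of $\Psi$ is at most $\delta^2q^{-n}$. By Chebyshev's inequality, $\Psi(\ell)\leq1/4$ outside a set of volume at most $64\delta^2q^{-n}$.

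Call $\ell$ \emph{good} if $\Psi(\ell)\leq1/4$ and \eqref{eqGood} holds. For good $\ell$, the split locus in $\CC_\ell(O_n)$ has volume at least $3/4-c'q^{-n/2}$. If $n_0$ is large enough, this exceeds both bounds of Proposition \ref{propVol} for the field $K_n$. So the pull-back of $Y$ is split along $\CC_\ell$. In particular it splits at all points of $\CC_\ell(O_{2n})$.

Choose $\lambda_0\in O_{2n}^\times$ with $O_{2n}=O_n\oplus O_n\lambda_0$. Then $(a,u)\mapsto a+\lambda_0u$ is a measure preserving bijection $\CL(O_n)\to O_{2n}^d$. If $x\in\CV(O_{2n})$ and $t(x)$ corresponds to $\ell$, then $(\lambda_0,x)\in\CC_\ell(O_{2n})$. Hence $Y$ splits at $x$ whenever $\ell$ is good. This proves \eqref{eqDouble}, with $c''=\delta(c'+64\delta^2)$.

\smallskip
{\sl Conclusion.} Enlarge $n_0$ so that $c''q^{-n_0}\leq1/8$, and so that $\vol\CV(O_m)>1/8$ for all $m\geq n_0$. This is possible because $\vol\CV(O_m)\to1$ by Lang--Weil. We can now apply \eqref{eqDouble} with $n,2n,4n,\dots$ in turn. We find that the volume of the split locus in $\CV(O_m)$ tends to $1$ along the sequence $m=2^jn$.

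By Lemma \ref{lemUnr} c), $Y$ extends to a torsor $\CY$ over $\CV\otimes O_n$, of degree $N$ say. Along the same sequence, $q^{-md}\,\#\CY(k_m)\to N$. By Lang--Weil, the geometric special fiber of $\CY$ has $N$ components, so it is trivial. Finally, $Y$ splits at some point of $\CV(O_n)$. So each of the $N$ components has a $k_n$-point, and the special fiber is trivial over $k_n$.
\end{proof}

\subsection{Proof of Theorem \ref{thmSmooth}}
For $n=n_0$ and for $n=n_0+1$, choose a grid in $\CV(O_n)$ as in Proposition \ref{propGrid}, for the field $K_n$ and $\varepsilon=1/8$. The elements algebraic over $\BQ$ are dense in $O_n$, so the representatives can be taken algebraic. Let $\Sigma$ be the set of closed points of $V$ underlying the two grids.

Let $Y$ split at $\Sigma$. By Proposition \ref{propLines}, it is split along $\CV\otimes O_n$ for both values of $n$. Hence it is unramified along $\CV$, and its geometric special fiber is trivial. The Frobenius of $k$ permutes the components of this fiber, and its $n_0$-th and $(n_0+1)$-th powers act trivially. So it acts trivially. \qed

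\section{Proofs of the main results}\label{s:proofs}

\subsection{Proof of Theorem \ref{thmModel}}\label{ss:model}
Condition 2) implies that $Y$ splits at all closed points, by properness and Hensel's lemma. For the converse we may assume $d=\dim U\geq1$. For each irreducible component $Z$ of $\CX_k$, choose an affine open subscheme $\CV_Z\subset\CX\smallsetminus\CH$ which is \'etale over $\BG_m^d$ and whose special fiber is a non-empty open subset of $Z$. Let $\Sigma$ be the union of the sets given by Theorem \ref{thmSmooth} for the $\CV_Z$. Let $Y$ be a torsor which splits at $\Sigma$. Then it is split along each $\CV_Z$.

Let $\CH'$ be an irreducible component of $\CH$. It is proper over $O$, so it meets $\CX_k$. Let $A$ be the strict henselization of $\CX$ at a generic point of $\CH'_k$. This is a regular local ring of dimension two, with parameters $\pi$ and $h$, where $h$ is an equation of $\CH'$. The torsor $Y$ extends to $\Spec A[1/h]$. It is tamely ramified along $h=0$, because the generic point of this divisor has characteristic zero. By Abhyankar's lemma \cite[XIII, 5.3]{SGA1}, its monodromy factors through the Galois group $\mu_m$ of $A[h^{\pm1/m}]$ over $A[1/h]$, for some $m$ prime to $p$. The absolute Galois group of the fraction field of $A/\pi$ maps onto $\mu_m$, since $h$ is a uniformizer of $A/\pi$. It acts trivially on the torsor, since $Y$ is split along each $\CV_Z$. Hence the torsor is trivial over $A[1/h]$, and $Y$ is unramified at the generic point of $\CH'$.

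By purity, $Y$ extends to a torsor over the regular scheme $\CX$. Its restriction to the normal scheme $Z$ is generically trivial, hence trivial. \qed

\subsection{Proof of Theorem \ref{thmLocal}}
We argue by Noetherian induction. It is enough to find a non-empty open $U\subset X$ and a finite set $\Sigma$ such that every covering of $X$ which splits at $\Sigma$ splits at all closed points of $U$. For this we may assume that $X$ is affine and integral.

By de Jong's theorem \cite[Thm.~6.5]{dJ}, followed by an unramified base change, there are a finite extension $K'/K$, a semi-stable pair $(\CX',\CH')$ over $O_{K'}$, and an alteration of $K$-schemes
\[
\alpha\colon X'\smallsetminus H'\to X .
\]
Choose a non-empty smooth open $U\subset X$ such that $U_1=\alpha^{-1}(U)\to U$ is finite \'etale. Let $U_2=U_1\times_UU_1$, and let $\CX_2$ be the normalization of the closure of $U_2$ in $\CX'\times_O\CX'$. It is normal and proper over $O$, it contains $U_2$ as a dense open subscheme, and it has two projections $p_1,p_2$ to $\CX'$. Let $I$ be the finite set of pairs $(Z,W)$, where $Z$ is an irreducible component of the special fiber of $\CX'$ and $W$ is a connected component of $p_1^{-1}(Z)\cap p_2^{-1}(Z)$.

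Consider a closed point $x\in U$, a point $\bar x\in U(\bar K)$ above it, and an element $\gamma\in\Gal(\bar K/K)$ which fixes $\bar x$. Choose $x_1\in U_1(\bar K)$ above $\bar x$. The points $x_1$ and $\gamma x_1$ specialize to the same closed point of $\CX'$, which lies on some $Z$. Hence the point $(x_1,\gamma x_1)\in U_2(\bar K)$ specializes into $W$, for some $(Z,W)\in I$. We then say that $(Z,W)$ \emph{occurs} for $(\bar x,\gamma)$, and that it occurs at $x$. This notion does not involve any covering.

Let $\Sigma_1$ be the image under $\alpha$ of the set given by Theorem \ref{thmModel} for $(\CX',\CH')$. For each element of $I$ which occurs at some point, choose one such point, and let $\Sigma_2$ be the set of chosen points. We claim that $\Sigma=\Sigma_1\cup\Sigma_2$ has the required property.

Let $Y$ be a torsor over $X$ under a finite group $Q$, acting on the right, which splits at $\Sigma$. Then $\alpha^*Y$ extends to a torsor $\CY'$ over $\CX'$, and we can choose a section $s_Z$ of $\CY'$ over each $Z$. Since $\CX_2$ is normal, the canonical isomorphism over $U_2$ extends to an isomorphism $\theta\colon p_1^*\CY'\to p_2^*\CY'$. For $(Z,W)\in I$, the connectedness of $W$ gives an element $g_{Z,W}\in Q$ such that
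\[
p_2^*s_Z=\theta(p_1^*s_Z)\cdot g_{Z,W}\quad\text{over }W.
\]

Suppose that $(Z,W)$ occurs for $(\bar x,\gamma)$, by means of $x_1$. Let $y\in\CY'(O_{\bar K})$ be the lift of $x_1$ which specializes into $s_Z$. Then $\gamma y$ is the lift of $\gamma x_1$ which specializes into $s_Z$. Both define points of the fiber $Y_{\bar x}$, and at $(x_1,\gamma x_1)$ the isomorphism $\theta$ is the identity of $Y_{\bar x}$. Hence $\gamma y=y\cdot g_{Z,W}$ in $Y_{\bar x}$. So $\gamma$ acts trivially on $Y_{\bar x}$ if and only if $g_{Z,W}=1$.

Since $Y$ splits at $\Sigma_2$, we have $g_{Z,W}=1$ for every pair which occurs. Some pair occurs for every $(\bar x,\gamma)$. Therefore $Y$ splits at all closed points of $U$. \qed

\subsection{Proof of Theorem \ref{thmGlobal}}
A covering of $X$ is trivial as soon as it is trivial over a non-empty open subset. So we may assume that $X$ is affine, with an \'etale morphism $t\colon X\to\BG_m^d$. After replacing $F$ by its algebraic closure in the function field of $X$, we may assume that $X$ is geometrically connected. The case $d=0$ is clear, so let $d\geq1$.

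By Hironaka's theorem, $X$ is the complement of a strict normal crossings divisor in a smooth projective variety. Spread this situation out, together with $t$, over a finitely generated subring of $F$. By Cassels' embedding theorem \cite{Ca}, there are a prime $p$ and an embedding $F\subset\BQ_p$ which maps this subring into $\BZ_p$. We obtain a semi-stable pair $(\overline\CX,\CH)$ over $\BZ_p$, with $\overline\CX$ smooth, such that $\CV=\overline\CX\smallsetminus\CH$ is affine, is \'etale over $\BG_m^d$ via $t$, and has generic fiber $X\otimes_F\BQ_p$.

Take the finite set given by Theorem \ref{thmSmooth} for $\CV$, with algebraic coordinates. Since $t$ is quasi-finite, its image $\Sigma_1$ in $X$ consists of closed points. Fix $x_0\in\Sigma_1$, and let $F_0$ be the Galois closure of its residue field over $F$. By Hilbert's irreducibility theorem, applied to $t\colon X\otimes_FF_0\to\BG_{m,F}^d$, there is a closed point $x_1\in X$ whose residue field is linearly disjoint from $F_0$. Set $\Sigma=\Sigma_1\cup\{x_1\}$.

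Let $Y$ be a torsor which splits at $\Sigma$. By \S\ref{ss:model}, $Y\otimes_F\BQ_p$ extends to a torsor over $\overline\CX$ with trivial special fiber. As $\overline\CX$ is proper, this torsor is trivial \cite[X, 2.1]{SGA1}. So $Y$ is geometrically trivial, and its connected components are isomorphic to $X\otimes_FF'$ for a finite Galois extension $F'/F$. The field $F'$ embeds in the residue fields of both $x_0$ and $x_1$. Hence $F'=F$. \qed

\begin{remark}
Let $F$ be a number field and $X=\BP^1_F\smallsetminus\{0,1,\infty\}$. Choose an embedding $F\subset\BQ_p$ with $p$ large. Then Propositions \ref{propGrid} and \ref{propVol} apply directly over $\BQ_p$, with $R=\{1,\dots,p^M\}$. So the integers $2,\dots,p^M$ form a test set, which is the statement on Belyi maps in the introduction.
\end{remark}

\subsection{Proof of Theorem \ref{thmCurve}}
We may assume that there is a section $x_0\in\CX(O)$. Choose $m\in\{2g,2g+1\}$ prime to $p$. By Riemann--Roch and base change, there is a $t\in H^0(\CX,\CO(mx_0))$ whose reduction has a pole of exact order $m$. The zeros of $t$ and of $dt$ are relative divisors of degrees $m$ and $2g+m-1$. Let $\CC$ be the complement of these divisors and of $x_0$. It is affine, and $t\colon\CC\to\BG_m$ is \'etale. Each fiber of $\CX\smallsetminus\CC$ has at most $6g+2$ geometric points, so we can take $b=8g+3$. By purity, a torsor over $X$ which is unramified along $\CC$ extends to $\CX$. Choose $c_1$ such that
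\[
c_1(g-1)\geq2c_0(8g+3)+6g+3\quad\text{for all }g\geq2 .
\]

Since $\CX(O)\smallsetminus\CC(O)$ has volume at most $(6g+2)/q$, part a) follows from Proposition \ref{propVol} a).

For b), the set $B\cap\CC(k)$ has more than $2c_0b+1$ elements. Let $\Delta$ be the union of the corresponding residue classes. Let $\Sigma$ consist of the points of $\Delta$ in a grid as in Proposition \ref{propGrid}, for $\varepsilon=1/q$, together with one lift of each remaining point of $B$. If a torsor splits at $\Sigma$, its split locus in $\CC(O)$ has volume greater than $2c_0b/q$. By Proposition \ref{propVol} a) it is unramified along $\CC$. \qed

\subsection{Proofs of Corollaries \ref{corDr} and \ref{corIh}}
For Corollary \ref{corDr}, take $\Sigma$ as in Theorem \ref{thmModel}. The maps $\CX_{\Gamma',k}\to\CX_{\Gamma,k}$ are local isomorphisms for the Zariski topology, so the coverings $X_{\Gamma'}$ split at all closed points.

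Conversely, a covering which splits at $\Sigma$ extends to $\CX_\Gamma$, and its pull-back to $\widehat\Omega_k$ is trivial over each irreducible component. The non-empty intersections of these components are connected, and their nerve is the Bruhat--Tits building, which is simply connected. So the pull-back to $\widehat\Omega_k$, and hence to $\widehat\Omega$, is trivial. The covering is therefore given by a finite $\Gamma$-set, which is of the form $\Gamma/\Gamma'$ if the covering is connected.

For Corollary \ref{corIh}, let $g\geq3$ be the genus of $X(N)$, and let $\omega$ be the Hodge bundle on the geometric special fiber. The Hasse invariant is a section of $\omega^{p-1}$ with simple zeros, and $\deg\omega\geq g-1$ by the Kodaira--Spencer isomorphism. So there are at least $(p-1)(g-1)>c_1(g-1)$ supersingular points. Apply Theorem \ref{thmCurve} b) to the set $B$ of these points. A covering which splits at $\Sigma$ extends to $\CX(N)$, and its special fiber splits at $B$. By Ihara's theorem the special fiber is trivial, and hence so is the covering. \qed

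\end{document}
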